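\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\SL}{\mathrm{SL}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{clm}[prop]{Claim}

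\title{The congruence subgroup problem in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Serre's conjecture that higher rank arithmetic groups over number fields, cocompact or not, have finite congruence kernel. It follows that a simple Lie group of rank at least two has $v^{\Theta(\log v)}$ conjugacy classes of lattices of covolume at most $v$.
\end{abstract}

\maketitle

\section{The main result and some consequences}

Let $k$ be a number field, $S$ a finite set of places containing the archimedean ones, and $G$ an absolutely almost simple, simply connected $k$-group. Reduction modulo the ideals of $\cO_S$ supplies the group $\Gamma=G(\cO_S)$ with many finite quotients. How far this supply is from being complete is measured by the \emph{congruence kernel} $C^S(G)$, the kernel of the map from the profinite completion $\widehat\Gamma$ to the congruence completion. Put $\rank_SG=\sum_{v\in S}\rank_{k_v}G$. We prove the following conjecture of Serre \cite{Se1}.

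\begin{thm}\label{thm:main}
Suppose that $\rank_SG\ge2$ and that $G$ is isotropic at every finite place in $S$. Then $C^S(G)$ is finite, and it is central in the $S$-arithmetic completion of $G(k)$.
\end{thm}

By Margulis' arithmeticity theorem, this settles the congruence subgroup problem for all irreducible lattices in higher rank semisimple real Lie groups. The finite group $C^S(G)$ is then dual to the metaplectic kernel, for which see \cite{PR1,PR3}.

Theorem \ref{thm:main} goes back to Bass, Milnor and Serre \cite{BMS} for $\SL_n$, $n\ge 3$, and to Serre \cite{Se1} for $\SL_2$. Raghunathan \cite{Rag} proved it for $k$-isotropic groups. Kneser \cite{Kn} treated anisotropic spin groups, and Rapinchuk and Tomanov extended his method to many other types. The survey \cite[\S5]{PR3} lists what was left: all anisotropic inner forms and most anisotropic outer forms of type $A_n$, the anisotropic triality forms of $D_4$, and most anisotropic forms of $E_6$. The closest recent work is that of Rapinchuk--Tralle \cite{RT} and Rapinchuk \cite{Ra}, which treats all types when $S$ is infinite and of positive density. Our argument does not distinguish between types, and it reduces the case of finite $S$ to theirs.

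Apart from classical material, the proof uses as black boxes three results from recent preprints. These are the theorem of \cite{RT,Ra} just mentioned, the Margulis--Platonov conjecture \cite{O2}, which is a hypothesis of that theorem, and a zero-free half-plane for Dedekind zeta functions \cite{CT,Liu}. They are stated in \S\ref{ss:notation}.

Gelander \cite{Ge} bounded the number of generators of a lattice linearly in its covolume $v$, and deduced that there are at most $v^{O(v)}$ arithmetic lattices of covolume at most $v$. He pointed out that in higher rank the congruence subgroup property would give the true order of growth. We now obtain it.

\begin{cor}
Let $H$ be a simple Lie group of real rank at least $2$, and let $L_H(v)$ be the number of conjugacy classes of lattices in $H$ of covolume at most $v$. There are $a,b>0$ such that for all large $v$
$$
v^{a\log v}\le L_H(v)\le v^{b\log v}.
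$$
\end{cor}

\begin{proof}
Belolipetsky and Lubotzky \cite[Theorem 1]{BL} proved the lower bound, and proved the upper bound assuming the conjectures of Serre and of Margulis--Platonov. Apply Theorem \ref{thm:main} and \cite{O2}.
\end{proof}

In higher rank, Gelander's linear bound on generators was made sublinear by Fr\k{a}czyk, Mellick and Wilkens \cite{FMW}, and logarithmic for non-uniform lattices by Lubotzky and Slutsky \cite{LSl}. A standard argument now gives a logarithmic bound for finite quotients in the cocompact case as well.

\begin{cor}
Let $\Gamma$ be as in Theorem \ref{thm:main}. There is $c=c(\Gamma)$ such that for every subgroup $\Delta$ of index $m\ge2$, the profinite group $\widehat\Delta$ is generated by at most $c\log m$ elements. In particular $b_1(\Delta,\BF_p)\le c\log m$ for every prime $p$.
\end{cor}

\begin{proof}
As $C^S(G)$ is finite, we may pass to the closure of $\Delta$ in the congruence completion. By the comparison of level and index (\cite{Lu}, \cite{BL}), it contains a principal congruence subgroup of index $m^{O(1)}$. The latter is the product of a quotient of $\widehat\Gamma$ and a pronilpotent group of bounded rank, so it has boundedly many generators.
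\end{proof}

\medskip
\noindent{\bf About the proof:} Suppose that we are given a non-congruence finite quotient. Conjugating it by elements with a prime denominator $q$ may produce $q$ different ones. In that case they attach to each $\gamma\in\Gamma$ which is diagonal modulo $q$ a pattern on $\BF_q^\times$, and the centralizer of $\gamma$ must preserve this pattern. Multiplying $\gamma$ by a very short element destroys the symmetry of the pattern, and so forces the whole centralizer to consist of $\ell$-th power residues modulo $q$. In higher rank the centralizer contains $\BZ^2$, and then for a given $\gamma$ this happens for very few $q$. There is no contradiction yet, because the short element depends on $q$. The key point is that multiplication by it is statistically invisible on $G(k)$-conjugacy classes. We conclude that conjugation produces nothing new at almost every split prime, and these primes can then be added to $S$.

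Several ingredients have a history. Serre \cite{Se1} already played the units of a torus against the congruence kernel. The use of generic tori, and the passage to a simple quotient of $C_1$ below, follow Prasad and Rapinchuk \cite{PR2,PR4}. Balanced commutators with small support are familiar from \cite{Bar,BS}. Moving within a rational conjugacy class by means of small split primes is the idea of Linnik's ergodic method \cite{Li}. We count lattice points as in \cite{GN}, and primes in Kummer extensions as in \cite{Ho}.

\section{The proof}

\subsection{Some notation and background}\label{ss:notation}

Embed $G$ in $\SL_N$ over $k$, and put
$$
\Gamma=G(k)\cap\SL_N(\cO_S),\qquad U_v=G(k_v)\cap\SL_N(\cO_v),\qquad U=\prod_{v\notin S}U_v .
$$
For a nonzero ideal $\fm$ of $\cO_S$, let $U(\fm)\le U$ be the kernel of reduction modulo $\fm$. Write $G(\BA)=G_S\times G(\BA^S)$ with $G_S=\prod_{v\in S}G(k_v)$. Let $W$ be the absolute Weyl group.

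Let $\widehat G$ be the completion of $G(k)$ in the topology defined by the finite index subgroups of $\Gamma$. It contains $\widehat\Gamma$ as an open subgroup, and strong approximation gives an exact sequence
$$
1\to C\to\widehat G\xrightarrow{\ \pi\ }G(\BA^S)\to1,\qquad C=C^S(G).
$$
Let $C_1$ be the closure of $[\widehat G,C]$. The index $e=[C:C_1]$ is finite, by the finiteness of the metaplectic kernel and of the abelianization of $G(k)$; see \cite{PR1,PR3}. Our task is to show that $C_1=1$.

The first external result extends the quasi-Riemann hypothesis of \cite{O1} to all number fields.

\begin{thm}[{\cite[Theorem 1.1]{CT}, see also \cite{Liu}}]\label{thm:zeta}
For every number field $E$, the function $\zeta_E(s)$ has no zero with $\mathrm{Re}\,s>31/32$.
\end{thm}

It follows that, for $E\ne\BQ$ and with an absolute implied constant,
\begin{equation}\label{eq:primes}
\#\{\text{primes }\mathfrak P\text{ of }E:\ Q<\Nm\mathfrak P\le2Q\}\ll Q+Q^{63/64}\log|d_E| .
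\end{equation}
Indeed, write $\sum_{\mathfrak a}\Lambda(\mathfrak a)\exp(-\Nm\mathfrak a/Q)$ as a Mellin integral and move the contour to $\mathrm{Re}\,s=63/64$. On that line $\zeta_E'/\zeta_E\ll\log|d_E|+[E:\BQ]\log(|s|+2)$, by the usual expansion over nearby zeros \cite[\S5]{LO}, and $[E:\BQ]\ll\log|d_E|$.

\begin{thm}[\cite{Ra,RT,O2}]\label{thm:dense}
Let $k_1/k$ be a finite Galois extension which splits $G$. Let $S'$ consist of the places of $k$ that split completely in $k_1$, except for a set of Dirichlet density zero. Then every finite index subgroup of $G(\cO_{S\cup S'})$ is a congruence subgroup.
\end{thm}

This is a special case of \cite[Theorem 1.1]{Ra}. Besides the absence of finite anisotropic places in $S\cup S'$, that theorem assumes the Margulis--Platonov conjecture: every noncentral normal subgroup of $G(k)$ is the preimage of an open normal subgroup of the product of the $G(k_v)$ over the finite anisotropic places. The conjecture is proved for all $G$ in \cite{O2}.

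We also need Clozel's property $(\tau)$. Let $\Pi$ be the representation of $G(\BA)$ on the functions of mean zero in $L^2(G(k)\backslash G(\BA))$.

\begin{thm}[{\cite{Cl}, \cite[\S4]{EMMV}}]\label{thm:tau}
There is a tensor power of $\Pi$ whose restriction to $G(k_w)$ is tempered for every place $w$ at which $G$ is isotropic.
\end{thm}

\emph{From now on we assume that $C_1\neq1$}, and we fix a continuous surjection $f:C_1\to F$ onto a finite simple group, possibly abelian. We make three further choices.

(a) Take an open normal subgroup $\widehat V$ of $\widehat\Gamma$ with $\widehat V\cap C\subset\ker f$, and an ideal $\fm_1$ with $U(\fm_1)\subset\pi(\widehat V)$. Put $\widehat\Gamma_0=\widehat VC_1\cap\pi^{-1}U(\fm_1)$ and $\Gamma_0=\Gamma\cap\widehat\Gamma_0$. Then $\widehat\Gamma_0\cap C=C_1$ and $\pi(\widehat\Gamma_0)=U(\fm_1)$. The formula $\rho(xc)=f(c)$, for $x\in\widehat V$ and $c\in C_1$, extends $f$ to a continuous homomorphism $\rho:\widehat\Gamma_0\to F$.

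(b) A maximal $k$-torus is \emph{generic} if the image of the Galois group in the automorphism group of its character lattice contains $W$. By \cite[Theorem 3.1]{PR2} there are finitely many places $v_i\notin S$ and maximal $k_{v_i}$-tori $T_i$ such that a maximal $k$-torus which is $G(k_{v_i})$-conjugate to $T_i$ for all $i$ is generic. The conjugates of the regular elements of $T_i(k_{v_i})$ form an open set which accumulates at $1$. Hence there are an ideal $\fm_0\subset\fm_1$ and a coset $\Xi\subset U(\fm_1)$ of $U(\fm_0)$ such that every $\gamma\in\Gamma\cap\Xi$ is regular semisimple and its centralizer $T_\gamma$ is generic.

(c) Let $k_1\supset k$ be a finite Galois extension of $\BQ$ which splits $G$. Let $\cV$ be the set of places of $k$ over the sufficiently large primes $q$ that split completely in $k_1$. Here ``large'' means that $q$ is prime to $S$, $\fm_0$, $e$, $|F|$ and $|\mathrm{Aut}(F)|$, and that $G$ extends to a split semisimple subgroup scheme of $\SL_N$ over $\cO_v=\BZ_q$ for $v\mid q$. For each $v\in\cV$ fix a split maximal torus $T$, a root $\alpha$ and a root homomorphism $u:\mathbb G_a\to G$ for $\alpha$, all over $\BZ_q$.

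Implied constants may depend on all these data, and on nothing chosen later. Let $U_v(q^j)$ be the principal congruence subgroups of $U_v$, and put $b=2N$. The matrices $u(a)$, for $a\in q^{-1}\BZ_q$, and $\alpha^\vee(q)^{\pm1}$ have denominators dividing $q^{N-1}$. So they conjugate $U_v(q^b)$ into $U_v(q)$. Call $t\in T(\BZ/q^j)$, or $t\in T(\BZ_q)$, \emph{regular mod $q$} if no root is $1$ on $t$ modulo $q$. By Hensel's lemma:
\begin{equation}\label{eq:hensel}
\parbox{0.85\textwidth}{if $x\in U_v$ reduces to an element of $T(\BZ/q^j)$ which is regular mod $q$, then $x$ is $U_v(q^j)$-conjugate to an element of $T(\BZ_q)$.}
\end{equation}

The group $\widehat G$ acts by conjugation on the continuous surjections $C_1\to F$, taken modulo inner automorphisms of $F$. The class $[f]$ is fixed by $\widehat\Gamma_0$. Call $v\in\cV$ \emph{inactive} if every element of $G(k_v)$ has a preimage in $\widehat G$ which fixes $[f]$, and \emph{active} otherwise. Most of the work goes into showing that active places have density zero.

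\subsection{Counting lattice points}

For $v\in S$ choose a maximal compact subgroup $K_v$ for which the Iwasawa and Cartan decompositions hold, and a $K_v$-invariant norm on $k_v^N$. Put $K=\prod K_v$. For $g\in G_S$ let $\|g\|$ be the largest of the operator norms of the $g_v^{\pm1}$. For small $\eta$ put
$$
V_\eta=\{g\in G_S:\ \|g_v^{\pm1}-1\|\le\eta\text{ for all }v\in S\}.
$$
This set is invariant under conjugation by $K$, it has volume at least $\eta^{O(1)}$, and $\Gamma\cap V_\eta^2=\{1\}$. We normalize Haar measures so that $G(k)\backslash G(\BA)$ and all the $U_v$ have volume $1$.

A \emph{box} is a product $\Omega=\prod_{v\in S}\Omega_v$ of bounded Borel sets. For $w\in\cV$ over $p$, put $\cD_w=U_w\alpha^\vee(p)U_w=\cD_w^{-1}$. There is $\theta>0$ such that
\begin{equation}\label{eq:gap}
\|\Pi(1_\Omega)\|\ll\vol(\Omega)^{1-\theta},\qquad\|\Pi(1_{\cD_w})\|\ll p^{-\theta}\vol(\cD_w).
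\end{equation}
To see this, recall that by Theorem \ref{thm:tau} and spectral transfer, the norm of a probability measure on $G(k_w)$ in $\Pi$ is at most a fixed positive power of its norm in the regular representation \cite[Chapter 5]{GN}. The first bound follows from the Kunze--Stein inequality (loc.\ cit.), applied to the factor of $\Omega$ of largest volume. The second follows because the Harish-Chandra function is $O(1/p)$ at $\alpha^\vee(p)$.

Write $\beta_V=1_V/\vol(V)$. Let $V$ be a compact symmetric identity neighborhood in $G(\BA)$ with $G(k)\cap V^2=\{1\}$. The periodization $\psi$ of $\beta_V$ has mean $1$ and $\|\psi\|_2^2=1/\vol(V)$. Unfolding the matrix coefficient of $\psi$ gives, for bounded compactly supported $\Phi$,
\begin{equation}\label{eq:unfold}
\Big|\sum_{\gamma\in G(k)}(\beta_V*\Phi*\beta_V)(\gamma)-\int\Phi\Big|\le\frac{\|\Pi(\Phi)\|}{\vol(V)} .
\end{equation}
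Taking $V=V_\eta\times U(\fm)$ and $\Phi=1_\Omega\otimes\tau$ we get:

\begin{lem}\label{lem:count}
Let $\Omega$ be a box and $\varphi=\beta_{V_\eta}*1_\Omega*\beta_{V_\eta}$. For every function $\tau:U/U(\fm)\to[-1,1]$,
$$
\sum_{\gamma\in\Gamma}\varphi(\gamma)\tau(\gamma)=\vol(\Omega)\int_U\tau+O\big((\Nm\fm/\eta)^{O(1)}\vol(\Omega)^{1-\theta}\big).
$$
\end{lem}

Note that $0\le\varphi\le1$, that $\varphi$ vanishes outside $V_\eta\Omega V_\eta$, and that $\varphi(g)=1$ if $V_\eta gV_\eta\subset\Omega$.

For $v\in\cV$ over $q$, put $\Gamma^*=\Gamma\cap U(\fm_0\fp_v^b)$ and $\Gamma_0^*=\Gamma^*\cap\Gamma_0$. Call an element \emph{short} if its norm is at most $q^{O(1)}$.

\begin{lem}\label{lem:short}
The groups $\Gamma^*$ and $\Gamma_0^*$ are generated by short elements, and $\Gamma^*/\Gamma_0^*$ has a set of at most $e$ short representatives.
\end{lem}

\begin{proof}
The ball $\{\|g\|\le R\}$ is a box whose volume grows like a positive power of $R$ at least. By Lemma \ref{lem:count}, every coset of $\Gamma^*$ in $\Gamma$ has a short representative. Since $\Gamma$ is finitely generated, Schreier's lemma gives short generators for $\Gamma^*$. As $[\Gamma^*:\Gamma_0^*]\le e$, words of bounded length in these give representatives and generators for $\Gamma_0^*$.
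\end{proof}

\subsection{Rigid elements are rare}

Let $\gamma\in G(k)$ be regular semisimple, with characteristic polynomial over $\cO_S$. Inside the algebra of $N\times N$ matrices put
$$
\Lambda_\gamma=G(k)\cap\cO_S[\gamma].
$$
This is a subgroup of $T_\gamma(k)$, by the Cayley--Hamilton theorem. It contains $\gamma$, and it lies in $\Gamma$ if $\gamma$ does. For $v\in\cV$ and a prime $\ell$, call $\gamma$ \emph{$(v,\ell)$-rigid} if $T_\gamma$ splits over $k_v$ and has a root $\beta$ with
$$
\beta(\Lambda_\gamma)\subset(k_v^\times)^\ell .
$$
Call $\gamma$ \emph{admissible} if it has infinite order, $T_\gamma$ is generic, and $\rank_{k_w}T_\gamma=\rank_{k_w}G$ for all $w\in S$. Let $\cE(v,\ell)$ be the set of admissible $(v,\ell)$-rigid elements. \emph{This set is invariant under conjugation by $G(k)$.}

In what follows $Q$ is a large parameter and
$$
\eta=\exp(-(\log Q)^4),\qquad Y=\exp((\log Q)^5),\qquad n=\lceil(\log Q)^6\rceil .
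$$

\begin{lem}\label{lem:rare}
Let $\gamma\in\Gamma$ be admissible, with $\log\|\gamma\|\ll n$. For a prime $\ell$ with $n^2\le\ell\le Q^{1/300}$, consider the primes $q\in(Q,2Q]$ such that $q\equiv1\pmod\ell$ and $\gamma$ is $(v,\ell)$-rigid for some $v\in\cV$ over $q$. Their number is $O(Q/\ell^2)$. For all but $O(n)$ values of $\ell$ it is $O(Q/\ell^3)$.
\end{lem}

\begin{proof}
Let $L$ be the splitting field of $T_\gamma$; its degree is bounded. By genericity, the Galois conjugates of any nontrivial character span a sublattice of finite index. So $T_\gamma$ is $k$-anisotropic, and $\chi(\gamma)$ is not a root of unity for any character $\chi\ne1$. In particular distinct weights of $T_\gamma$ on $k^N$ take distinct values at $\gamma$. Hence $T_\gamma(k)\subset k[\gamma]$, and $L$ is the splitting field of the minimal polynomial of $\gamma$. The discriminant $d\in\cO_S$ of this polynomial satisfies $\log|\cO_S/d\cO_S|\ll n$.

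Let $\mathfrak O$ be the integral closure of $\cO_S$ in $k[\gamma]$, and $\cU=T_\gamma(k)\cap\mathfrak O$. This is the group of $S$-units of $T_\gamma$. By Dirichlet's theorem for tori \cite[\S5.4]{PlR} it is finitely generated, of rank
$$
\sum_{w\in S}\rank_{k_w}T_\gamma=\rank_SG\ge2 .
$$
Since $d\mathfrak O\subset\cO_S[\gamma]$, the group $\Lambda_\gamma$ contains the kernel of $\cU\to(\mathfrak O/d\mathfrak O)^\times$. So $J=[\cU:\Lambda_\gamma]$ satisfies $\log J\ll n$, and has $O(n)$ prime divisors.

Let $\beta$ be a root of $T_\gamma$. We claim that it induces an injection of $\cU/\cU^\ell$ into $L(\mu_\ell)^\times/(L(\mu_\ell)^\times)^\ell$. Suppose that $\beta(y)$ is an $\ell$-th power in $L(\mu_\ell)$. As $[L(\mu_\ell):L]$ is prime to $\ell$, it is an $\ell$-th power in $L$, and so are its Galois conjugates. The $W$-orbit of $\beta$ spans a sublattice of bounded index, and $\ell$ is large, so $y\in T_\gamma(L)^\ell$. Taking the norm to $k$ gives $y\in T_\gamma(k)^\ell$, and an $\ell$-th root of $y$ is integral over $\cO_S$. This proves the claim.

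Next, $\gamma\notin\cU^\ell$. Otherwise $\beta(\gamma)$ would have an $\ell$-th root in $L$. This root would have height $O(n/\ell)=O(1/n)$ without being a root of unity, contrary to Northcott's theorem.

Put $r=2$ if $\ell\nmid J$, and $r=1$ otherwise. We have shown that there are $y_1,\dots,y_r\in\Lambda_\gamma$ such that
$$
E_\beta=L\big(\mu_\ell,\beta(y_1)^{1/\ell},\dots,\beta(y_r)^{1/\ell}\big)
$$
is Galois of degree $\asymp\ell^{r+1}$ over $L$. Since the $\beta(y_i)$ are $S$-units, $E_\beta/k$ is unramified outside $S$, $d$ and $\ell$. The standard bound for the discriminant in terms of the degree and the ramified primes \cite[\S1]{Se2} gives $\log|d_{E_\beta}|\ll\ell^3n\log\ell$.

If $q$ is one of the primes to be counted, then some $E_\beta$ embeds in $\BQ_q$. So a prime of $L$ of norm $q$ splits completely in $E_\beta$, and $E_\beta$ has $\gg\ell^{r+1}$ primes of norm $q$. By \eqref{eq:primes} the number of such $q$ is
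$$
\ll\ell^{-r-1}(Q+Q^{63/64}\ell^4n)\ll Q/\ell^{r+1}.\qedhere
$$
\end{proof}

\subsection{Making an element rigid}

Let $v\in\cV$ lie over $q$, and let $\ell$ be a prime dividing $q-1$. Let $\Theta\subset U_v$ be the set of elements whose reduction modulo $q^b$ is an element $t\in T(\BZ/q^b)$, regular mod $q$, such that $\alpha(t)$ is an $\ell$-th power modulo $q$.

\begin{prop}\label{prop:plant}
Suppose that $v$ is active and $\ell>\max(|F|,[\Gamma:\Gamma_0])$. There is a set $\cH\subset\Gamma^*$ of $O(1)$ elements, each with $\log\|h\|\ll(\log q)^3$, with the following property. For every $\gamma\in\Gamma\cap U(\fm_1)$ with $\gamma_v\in\Theta$, there is $h\in\cH$ such that $\gamma h$ is $(v,\ell)$-rigid.
\end{prop}

\begin{proof}
The group $\widetilde G=\widehat G/C_1$ is a central extension of $G(\BA^S)$ by a group of order $e$. Its subgroup $\widetilde U=\widehat\Gamma_0/C_1$ maps isomorphically onto $U(\fm_1)$. For $a\in k_v$ let $\tilde u(a)\in\widetilde G$ be the $e$-th power of any lift of $u(a/e)$. Lifts of elements of the divisible group $u(k_v)$ commute, so $\tilde u$ is a homomorphism. Being canonical, it is equivariant under the normalizer of $u(k_v)$. Also $\tilde u(\BZ_q)\subset\widetilde U$, as $q\nmid e$.

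Represent each $a\in\BF_q$ by an integer, choose a lift $\hat u_a\in\widehat G$ of $\tilde u(a/q)$, and put $f_a(x)=f(\hat u_a^{-1}x\hat u_a)$ for $x\in C_1$. The additive group $\BF_q=q^{-1}\BZ_q/\BZ_q$ permutes the classes $[f_a]$ by translation. The subgroup $U_v$ is maximal in $G(k_v)$, being a maximal parahoric, so together with $u(1/q)$ it generates $G(k_v)$. Since $v$ is active,
\begin{equation}\label{eq:moves}
\BF_q\text{ does not fix }[f].
\end{equation}

Let $\Delta=\{x\in\widehat\Gamma_0:\pi(x)_v\in T(\BZ_q)U_v(q^b)\}$. The root $\alpha$ gives a homomorphism $\bar\alpha:\Delta\to\BF_q^\times$, and we write $xa=\bar\alpha(x)a$ for $a\in\BF_q$. We claim that
$$
\hat u_{xa}^{-1}\,x\,\hat u_a\in\widehat\Gamma_0\qquad(x\in\Delta).
$$
It suffices to check this in $\widetilde G$, in two cases. If $x\in\widetilde U$ has its $v$-component in $T(\BZ_q)$, it follows from the equivariance of $\tilde u$. If $x$ ranges over the copy of $U_v(q^b)$ in $\widetilde U$, then conjugation by $\tilde u(a/q)$ is a continuous homomorphism from this pro-$q$ group to $\widetilde U\times C/C_1$. Its second component is trivial because $q\nmid e$.

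Thus $c(x,a)=\rho(\hat u_{xa}^{-1}x\hat u_a)$ is defined, and
$$
c(xy,a)=c(x,ya)\,c(y,a).
$$
On $\ker\bar\alpha$ each $\rho_a=c(\cdot,a)$ is a continuous homomorphism extending $f_a$. The group $\Gamma_0^*$ lies in $\ker\bar\alpha$, and its closure contains $C_1$.

Let $\Delta_\ell=\bar\alpha^{-1}((\BF_q^\times)^\ell)$, and let $I=\BF_q^\times/(\BF_q^\times)^\ell$, viewed as a set of $\ell$ subsets of $\BF_q^\times$.

\begin{clm}\label{clm}
There are a function $\nu$ on $\Delta_\ell\times I$ and a set $\cH_0\subset\Gamma_0^*$ of at most $|F|$ elements, each with $\log\|h\|\ll(\log q)^3$, such that:

(i) $\nu(x,yj)=\nu(x,j)$ whenever $y\in\Delta$ commutes with $x$;

(ii) for every $x\in\Delta_\ell$ there is $h\in\cH_0$ such that $\nu(xh,\cdot)$ is not constant.
\end{clm}

\noindent{\bf Case 1:} $F=\BZ/p$. Put $\nu(x,j)=\sum_{a\in j}c(x,a)$. This is a homomorphism in $x\in\Delta_\ell$. If $xy=yx$ then $c(x,ya)+c(y,a)=c(y,xa)+c(x,a)$, and summing over $a\in j$ gives (i).

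Suppose that the homomorphisms $\nu(\cdot,j)$ all agree on $\Gamma_0^*$, hence on $C_1$. Let $\chi:\BF_q^\times\to\overline\BF_p^\times$ be a character of order $\ell$, which exists since $\ell>p$. Then $\sum_{a\ne0}\chi(a)f_a=0$. Decompose the $\overline\BF_p$-span of the $f_a$ under the characters of the additive group $\BF_q$. On a nontrivial character, the operator $\sum_{a\neq 0}\chi(a)[a]$ acts by a Gauss sum. This is nonzero, since its product with the Gauss sum of $\chi^{-1}$ is $\pm q$ and $q\ne p$. So $f$ is $\BF_q$-invariant, contrary to \eqref{eq:moves}.

By Lemma \ref{lem:short}, some short $h\in\Gamma_0^*$ therefore has $\nu(h,\cdot)$ nonconstant. The set $\cH_0=\{1,h\}$ satisfies (ii).

\medskip
\noindent{\bf Case 2:} $F$ is nonabelian. The kernels of the $f_a$ are pairwise distinct. Otherwise $\BF_q$, having prime order, would preserve $\ker f$ and map to $\mathrm{Out}(F)$. This map is trivial as $q\nmid|\mathrm{Aut}(F)|$, contradicting \eqref{eq:moves}. Hence $(\rho_a,\rho_{a'})$ maps $\Gamma_0^*$ onto $F\times F$ whenever $a\ne a'$. By Lemma \ref{lem:short}, every element of $F\times F$ is the image of a short element.

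Define the \emph{support} of $h\in\Gamma_0^*$ as $\{a\in\BF_q^\times:\rho_a(h)\ne1\}$. Let $A\subset\BF_q^\times$ contain two points $a\ne a'$. Take $|F|^2$ short elements $r_i$ with distinct images under $(\rho_a,\rho_{a'})$. At each point $a''\in A$, two of the $r_i$ have the same image under $\rho_{a''}$. So some $s=r_i^{-1}r_{i'}$ with $i\ne i'$ is trivial on at least $|F|^{-4}|A|$ points of $A$, while its support contains $a$ or $a'$. Replace $A$ by its intersection with the support of $s$ and repeat. Starting with $A=\BF_q^\times$, we obtain $t=O(\log q)$ short elements whose supports intersect in exactly one point $a_0$.

If the supports of $h$ and $h'$ contain $a_0$, then so does the support of $[h,rh'r^{-1}]$ for a suitable short $r\in\Gamma_0^*$, because $F$ is nonabelian simple. This support lies in the intersection of the former two. Combine our $t$ elements in this way along a binary tree of depth $\lceil\log_2t\rceil$. Each level multiplies the bound on $\log\|\cdot\|$ by $4$ and adds $O(\log q)$. The result has support $\{a_0\}$ and $\log\|\cdot\|\ll t^2\log q$. Multiplying boundedly many of its conjugates by short elements, we obtain for each $z\in F$ an element $h_z$ with
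$$
\rho_{a_0}(h_z)=z,\qquad\rho_a(h_z)=1\quad(a\ne0,a_0),\qquad\log\|h_z\|\ll(\log q)^3 .
$$
Let $\cH_0=\{h_z:z\in F\}$.

For $x\in\Delta_\ell$ let $o$ be the order of $\bar\alpha(x)$, and for $a\ne0$ put
$$
\mathrm{hol}(x,a)=c(x^o,a)=c(x,x^{o-1}a)\cdots c(x,xa)\,c(x,a).
$$
Let $\nu(x,j)$ be the number of $a\in j$ with $\mathrm{hol}(x,a)=1$. If $y$ commutes with $x$, then $\mathrm{hol}(x,ya)$ is conjugate to $\mathrm{hol}(x,a)$ by $c(y,a)$. This gives (i), and shows that the vanishing of $\mathrm{hol}(x,a)$ depends only on the $\langle x\rangle$-orbit of $a$.

Since $c(xh_z,a)=c(x,a)\rho_a(h_z)$, replacing $x$ by $xh_z$ multiplies $\mathrm{hol}(x,a_0)$ by $z$ and changes nothing outside the orbit of $a_0$. So as $z$ varies, $\nu(xh_z,j)$ takes two different values for the coset $j$ containing $a_0$, and does not change for the other cosets. This gives (ii) and proves Claim \ref{clm}.

\medskip
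Let $\cH$ consist of the products $sh$, where $h\in\cH_0$ and $s$ is one of the representatives in Lemma \ref{lem:short}. Let $\gamma$ be as in the proposition. Then $\gamma\in\widehat\Gamma_0C$, and the closure of $\Gamma^*$ contains $C$, so $\gamma s\in\Gamma_0$ for some representative $s$. Thus $\gamma s\in\Delta_\ell$. Choose $h\in\cH_0$ such that $\nu(\gamma',\cdot)$ is not constant, where $\gamma'=\gamma sh$.

By \eqref{eq:hensel}, $T_{\gamma'}=gTg^{-1}$ over $k_v$ for some $g\in U_v(q^b)$. Let $y\in\Lambda_{\gamma'}$. Then $y_v=gtg^{-1}$ with $t\in T(\BZ_q)$, and $y^m\in\Gamma_0$ for some $1\le m<\ell$. So $y^m$ lies in $\Delta$ and commutes with $\gamma'$. By (i) it does not act transitively on $I$. As $\ell$ is prime, $\alpha(t)^m$ is an $\ell$-th power modulo $q$. Hence $\alpha(t)\in(\BZ_q^\times)^\ell$, and $\gamma'$ is $(v,\ell)$-rigid.
\end{proof}

\subsection{The main proposition}

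Let $\cN=\{g\in G_S:\|g\|\le2\}$. Fix $g_0\in G_S$ whose component at each isotropic place lies in a maximal split torus, in the interior of the positive chamber. Consider the bi-$K$-invariant boxes
$$
B_j=\cN^jg_0^n\cN^j\qquad(1\le j\le4).
$$
Their volumes are at least $\exp(cn)$ for some $c>0$. They are comparable to each other, because $\cN^4$ is covered by finitely many left, and finitely many right, translates of $\cN$. If $\log\|h\|\ll(\log Q)^3$, then $hV_\eta h^{-1}$ shrinks to the identity as $Q\to\infty$. In particular $V_\eta B_jhV_\eta\subset B_{j+1}h$.

Fix $A_0$ so that $\|g\|\le\exp(A_0n)$ on $B_3h$ for all such $h$, once $Q$ is large. Define a measure $\mu$ on $\Gamma$ by
$$
\mu(\gamma)=\frac1{\vol(\cN\gamma K)}\quad\text{if }\|\gamma\|\le\exp(A_0n),\qquad\mu(\gamma)=0\quad\text{otherwise.}
$$
With $A=\rank_SG$ we have
\begin{equation}\label{eq:mass}
\mu(\Gamma)\ll n^A .
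\end{equation}
Indeed, by the Cartan decomposition the support of $\mu$ is covered by $O(n^A)$ sets $\cN gK$. By discreteness, each contains $O(\vol(\cN gK))$ points $\gamma$ of $\Gamma$. For each of these points, $\vol(\cN gK)\le\vol(\cN^2\gamma K)\ll\vol(\cN\gamma K)$.

The measure $\mu$ depends only on $Q$. This is the point of the following statement.

\begin{prop}\label{prop:main}
Let $Q$ be large, let $v$ be an active place over $q\in(Q,2Q]$, and let $\ell$ be a prime divisor of $q-1$ with $n^2\le\ell\le Q^{1/300}$. Then
$$
\mu\big(\Gamma\cap\cE(v,\ell)\big)\gg1/\ell .
$$
\end{prop}

The proof rests on two lemmas. The first takes care of admissibility.

\begin{lem}\label{lem:lox}
Let $\cH\subset G_S$ consist of $O(1)$ elements with $\log\|h\|\ll(\log Q)^3$. There is a box $B'\subset B_1$ with $\vol(B')\gg\vol(B_1)$ such that the following holds. If $g\in V_\eta B'V_\eta$, $h\in\cH$, and $gh$ is regular semisimple at each $w\in S$, then $gh$ has infinite order and its centralizer has the same $k_w$-rank as $G$ for each $w\in S$.
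\end{lem}

\begin{proof}
We work at one isotropic place $w\in S$ and omit it from the notation. Let $P$ be the minimal parabolic subgroup defined by $g_0$. Let $\mathfrak n$ be the Lie algebra of its unipotent radical, $m=\dim\mathfrak n$, and $\sigma=\bigwedge^m\mathrm{Ad}$, with a $K$-invariant norm. Let $\xi$ span $\bigwedge^m\mathfrak n$. A scalar multiple of $\sigma(g_0^n)$ differs from a rank one projection $\xi\otimes\xi^*$ by an operator which is exponentially small in $n$. The line of $\xi$ is preserved by $P$, and that of $\xi^*$ by the opposite parabolic $P^-$.

Let $g\in B_1$ and $h\in\cH$. Use $G=KP=P^-K$ and $\log\|h\|=o(n)$. We get $\kappa_1,\kappa_2\in K$ such that, for every $\kappa\in K$, a scalar multiple of $\sigma(\kappa gh)$ equals
$$
\sigma(\kappa\kappa_1)(\xi\otimes\xi^*)\sigma(\kappa_2)+o(1),
$$
uniformly. The trace of the main term is $\xi^*(\sigma(\kappa_2\kappa\kappa_1)\xi)$. The function $\kappa\mapsto\xi^*(\sigma(\kappa)\xi)$ is nonzero on the big cell $P^-P$, hence almost everywhere on $K$. So there is $\varepsilon\gg1$ such that, for each $g\in B_1$, at least half of all $\kappa\in K$ satisfy
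$$
|\tr\,\sigma(\kappa gh)|\ge\varepsilon\|\sigma(\kappa gh)\|\qquad\text{for all }h\in\cH .
$$
Let $B'$ consist of those $g\in B_1$ for which this holds with $\kappa=1$. As $B_1$ is left $K$-invariant, $B'$ has at least half its volume.

For $g\in V_\eta B'V_\eta$, a scalar multiple of $\sigma(gh)$ is $o(1)$-close to a rank one operator whose norm and trace have size $\asymp1$. So $\sigma(gh)$ has a simple eigenvalue which is strictly larger in absolute value than all the others. In particular $gh$ has infinite order, and the $m$-th largest eigenvalue of $\mathrm{Ad}(gh)$ is strictly larger in absolute value than the next one.

Let $T'$ be the centralizer of $gh$. Its roots $\beta$ with $|\beta(gh)|>1$ span the nilradical of a parabolic $k_w$-subgroup, so their number $m'$ is at most $m$. If $m'<m$, the two eigenvalues just mentioned would both have absolute value $1$. Hence this parabolic is minimal. The center of its Levi subgroup containing $T'$ lies in $T'$, and contains a maximal $k_w$-split torus of $G$.
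\end{proof}

The second lemma says that a set which is invariant under rational conjugation is statistically almost invariant under conjugation by $K\times U_v$. Given $\cE\subset G(k)$, $\Omega\subset G_S$ and $\Theta'\subset U_v$, let $\mathsf N(\Omega,\Theta')$ be the number of $\gamma\in\Gamma\cap\cE$ with $\gamma_S\in\Omega$ and $\gamma_v\in\Theta'$.

\begin{lem}\label{lem:invariance}
Let $\cE$ be invariant under conjugation by $G(k)$. Let $v\in\cV$ lie over $q\in(Q,2Q]$, let $\Theta$ be a union of cosets of $U_v(q^b)$ in $U_v$, and let $\log\|h\|\ll(\log Q)^3$. For all $\kappa\in K$ and $\lambda\in U_v$,
$$
\mathsf N(B_2h,\Theta)\le3\,\mathsf N(\kappa^{-1}B_3h\kappa,\ \lambda^{-1}\Theta\lambda)+O\big(\vol(B_1)\,Y^{-1/2}\big).
$$
\end{lem}

\begin{proof}
Choose one place $w\in\cV$ over each prime $p\in(Y,2Y]$ that splits completely in $k_1$. There are $\gg Y/\log Y$ of them. Let $\cG_w$ be the set of $g\in G(k)$ with
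$$
g_S\in V_\eta\kappa,\qquad g_v\in U_v(q^b)\lambda,\qquad g_w\in\cD_w,
$$
and with $g_{w'}\in U_{w'}$ at all other places. Apply \eqref{eq:unfold} with $V=V_{\eta/4}\times U(\fp_v^b)$, taking for $\Phi$ the indicator function of the same conditions with $\eta/4$ in place of $\eta$. By \eqref{eq:gap} the relative error is $O(p^{-\theta}\eta^{-O(1)})=o(1)$. Hence
$$
|\cG_w|\ge\eta^{O(1)}\vol(\cD_w).
$$
As $\Gamma\cap V_\eta^2=\{1\}$, the cosets $gU_w$ for $g\in\cG_w$ are distinct, and so are the cosets $g^{-1}U_w$.

Let $\cR_w\subset G(k_w)$ be the set of conjugates of the elements of $T(\BZ_p)$ which are regular mod $p$. The fixed set of such an element in the building is the apartment of its torus \cite[3.6.1]{Ti}. The group $U_w$ is transitive on the apartments through its vertex. So each $x\in\cR_w\cap U_w$ is $U_w$-conjugate into $T(\BZ_p)$. By the Cartan decomposition, $x$ then fixes at least one and at most $|W|$ of the cosets $gU_w\subset\cD_w$. By \eqref{eq:hensel}, $\cR_w\cap U_w$ is a union of cosets of $U_w(p)$, and its volume is $\gg1$.

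For $x\in U$ put
\begin{align*}
\omega_w(x)&=\#\{g\in\cG_w:\ x_w\in\cR_w\cap gU_wg^{-1}\},\\
\omega'_w(x)&=\#\{g\in\cG_w:\ x_w\in\cR_w\cap g^{-1}U_wg\}.
\end{align*}
These functions are bounded by $|W|$ and depend only on $x_w$ modulo $p^b$. The number $\delta_w=\vol(\cR_w\cap U_w\cap gU_wg^{-1})$ is the same for all $g\in\cD_w=\cD_w^{-1}$. Summing over the cosets in $\cD_w$ gives $\delta_w\vol(\cD_w)\ge\vol(\cR_w\cap U_w)\gg1$. So $\omega_w$ and $\omega_w'$ have the same mean $M_w=|\cG_w|\delta_w\ge\eta^{O(1)}$.

Put $\omega=\sum_w\omega_w$, $\omega'=\sum_w\omega'_w$ and $M=\sum_wM_w$. Then $M\ge Y^{1/2}$. By independence, $\omega$ and $\omega'$ have variance at most $|W|M$ on $U$.

Let $\Omega_1$ be $B_2h$ or $\kappa^{-1}B_3h\kappa$. The box $\Omega=V_\eta\Omega_1V_\eta$ has volume $\asymp\vol(B_1)$, and its function $\varphi$ majorizes $1_{\Omega_1}$. Expand $(\omega-M)^2$ into $O(Y^2)$ products $(\omega_w-M_w)(\omega_{w'}-M_{w'})$ and apply Lemma \ref{lem:count} to each. The total error is $Y^{O(1)}\vol(B_1)^{1-\theta}$, which is $o(\vol(B_1))$ since $\log Y=o(n)$. Therefore
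\begin{equation}\label{eq:variance}
\sum_{\gamma\in\Gamma\cap\Omega_1}(\omega(\gamma)-M)^2\ll M\vol(B_1),
\end{equation}
and likewise for $\omega'$.

Let $X$ and $X'$ be the sets counted by $\mathsf N$ on the left and on the right of the lemma. Suppose that $\gamma\in X$ and that $g\in\cG_w$ is counted by $\omega_w(\gamma)$. Then $\gamma'=g^{-1}\gamma g$ lies in $\cE$ and is integral outside $S$. Its components at $S$ and $v$ lie in $\kappa^{-1}B_3h\kappa$ and $\lambda^{-1}\Theta\lambda$. So $\gamma'\in X'$, and $g$ is counted by $\omega'_w(\gamma')$. The map $(\gamma,g)\mapsto(\gamma',g)$ is injective, whence
$$
\sum_{\gamma\in X}\omega(\gamma)\le\sum_{\gamma'\in X'}\omega'(\gamma').
$$
Finally, we have the pointwise inequalities
$$
1\le\frac{2\omega}M+\frac{4(\omega-M)^2}{M^2},\qquad\frac{2\omega'}M\le3+\frac{4(\omega'-M)^2}{M^2}.
$$
Together with \eqref{eq:variance} they give $|X|\le3|X'|+O(\vol(B_1)/M)$.
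\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $\Theta$ and $\cH$ be as in Proposition \ref{prop:plant}, let $B'$ be as in Lemma \ref{lem:lox}, and let $\cE=\cE(v,\ell)$. The $\ell$-th power condition holds on a proportion at least $1/\ell$ of $T(\BF_q)$, and regularity fails on a proportion $O(1/q)$. So
\begin{equation}\label{eq:theta}
\vol(\Theta)\gg\ell^{-1}\vol\big(T(\BZ_q)U_v(q^b)\big)\ge Q^{-O(1)}.
\end{equation}
By Lemma \ref{lem:count} there are $\gg\vol(B_1)\vol(\Theta)$ elements $\gamma\in\Gamma\cap\Xi$ with $\gamma_S\in V_\eta B'V_\eta$ and $\gamma_v\in\Theta$. For each of them, some $\gamma h$ with $h\in\cH$ is $(v,\ell)$-rigid. The element $\gamma h$ still lies in $\Xi$, with $v$-component in $\Theta$, and it is admissible by (b) and Lemma \ref{lem:lox}. As $|\cH|=O(1)$, there is a single $h\in\cH$ with
$$
\mathsf N(B_2h,\Theta)\gg\vol(B_1)\vol(\Theta).
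$$
The error term in Lemma \ref{lem:invariance} is negligible in comparison. Averaging that lemma over $\kappa$ and $\lambda$, we get
\begin{equation}\label{eq:average}
\vol(B_1)\vol(\Theta)\ll\sum_{\gamma\in\Gamma\cap\cE}\mathbb P_\kappa(\kappa\gamma\kappa^{-1}\in B_3h)\ \mathbb P_\lambda(\lambda\gamma\lambda^{-1}\in\Theta).
\end{equation}

We bound the two probabilities. By left $K$-invariance of $B_3$, the first equals $\psi_3(\gamma)$, where $\psi_j(g)=\mathbb P_\kappa(g\kappa h^{-1}\in B_j)$. It vanishes outside the support of $\mu$. We have $\psi_4\ge\psi_3(\gamma)$ on $\cN\gamma K$, and $\int\psi_4=\vol(B_4)$. Hence
$$
\psi_3(\gamma)\le\vol(B_4)\,\mu(\gamma).
$$
For the second, suppose that $\lambda$ and $\lambda'$ both conjugate $\gamma$ into $\Theta$. By \eqref{eq:hensel}, $\lambda'\lambda^{-1}$ is congruent modulo $q^b$ to an element of $U_v$ which normalizes $T$. So the second probability is at most $|W|\vol(T(\BZ_q)U_v(q^b))$, which is $O(\ell\,\vol(\Theta))$ by \eqref{eq:theta}. Substituting in \eqref{eq:average} gives $1\ll\ell\,\mu(\Gamma\cap\cE)$.
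\end{proof}

\subsection{Consequences of the main proposition}

\begin{cor}\label{cor:density}
The active places have Dirichlet density zero.
\end{cor}

\begin{proof}
Let $\mathcal P$ be the set of primes in $(Q,2Q]$ lying under an active place, and choose such a place $v(q)$ for each $q\in\mathcal P$. Put $z=n^{A+2}$. Let $\mathcal P'$ consist of those $q\in\mathcal P$ for which $q-1$ has a prime divisor $\ell\in[z,Q^{1/300}]$. With $\ell$ running over the primes in this range, Proposition \ref{prop:main} gives
$$
|\mathcal P'|\ll\sum_{\gamma\in\Gamma}\mu(\gamma)\sum_\ell\ell\cdot\#\{q\in\mathcal P:\ q\equiv1\ (\mathrm{mod}\ \ell),\ \gamma\in\cE(v(q),\ell)\}.
$$
Only admissible $\gamma$ contribute. By Lemma \ref{lem:rare} the inner sum is
$$
\ll\sum_{\ell\ge z}\frac Q{\ell^2}+n\,\frac Qz\ll\frac{nQ}z .
$$
So $|\mathcal P'|\ll Q/n$, by \eqref{eq:mass}.

The primes of $\mathcal P\setminus\mathcal P'$ avoid the class $0$ modulo every prime up to $Q^{1/300}$, and also the class $1$ modulo every prime in $[z,Q^{1/300}]$. By Brun's sieve \cite[Theorem 2.2]{HR} there are $O(Q\log z/(\log Q)^2)$ of them. Altogether
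$$
|\mathcal P|\ll\frac{Q\log\log Q}{(\log Q)^2}.
$$
Summing over $Q=2^j$ shows that $\sum1/\Nm\fp_v$, taken over the active places, converges.
\end{proof}

Let $S'$ be the set of inactive places in $\cV$. Up to a set of density zero, it is the set of all places of $k$ which split completely in $k_1$. So Theorem \ref{thm:dense} applies to it. Let $G_{S'}\lhd G(\BA^S)$ be the restricted product of the $G(k_v)$ over $v\in S'$, and let $R=\pi^{-1}(G_{S'})$.

\begin{cor}\label{cor:normal}
Let $Z\subset R$ be a closed normal subgroup of $\widehat G$ such that $\pi(Z)\supset G(k_v)$ for all $v\in S'$. Then $Z=R$.
\end{cor}

\begin{proof}
As $C$ is compact, $\pi(Z)$ is closed. So $\pi(Z)=G_{S'}$ and $R=ZC$. Let $\widehat V$ be any compact open subgroup of $\widehat G$. Then $\widehat VZ$ is an open subgroup of finite index in $\widehat VR$, and $G(k)\cap\widehat VR$ is commensurable with $G(\cO_{S\cup S'})$. By Theorem \ref{thm:dense}, $G(k)\cap\widehat VZ$ contains $G(k)\cap\pi^{-1}(U'\times G_{S'})$ for some compact open subgroup $U'$ of $G(\BA^{S\cup S'})$. Taking closures gives $C\subset\widehat VZ$. Since $\widehat V$ is arbitrary and $Z$ is closed, $C\subset Z$.
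\end{proof}

\subsection{Finishing the proof}

Let $D$ be the intersection of all the $\widehat G$-conjugates of $\ker f$. It is a closed normal subgroup of $\widehat G$, properly contained in $C_1$. We show that $C/D$ is central in $\widehat G/D$. This contradicts the definition of $C_1$.

Let $Z$ be the group of elements of $R$ which centralize $C_1/D$. For $v\in S'$ put $R_v=\pi^{-1}(G(k_v))$. Since $v$ is inactive, $R_v$ is the product of $C$ and the stabilizer of $[f]$ in $R_v$. Now $C$ is central modulo $C_1$, and $C_1$ fixes $[f]$. So $[R_v,R_v]$ fixes $[f]$. Being normal in $\widehat G$, it fixes all translates of $[f]$.

If $F$ is abelian, it follows that $[R_v,R_v]$ centralizes $C_1/D$. If $F$ is nonabelian, then $C_1/D$ is the direct product of the quotients of $C_1$ by the distinct conjugates of $\ker f$, and $[R_v,R_v]$ acts on each factor by inner automorphisms. In both cases $[R_v,R_v]\subset ZC_1$. As $G(k_v)$ is perfect, $\pi(Z)\supset G(k_v)$. By Corollary \ref{cor:normal}, $Z=R$.

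Thus $R$ acts trivially on $C_1/D$ and on $C/C_1$, so it acts on $C/D$ through an abelian group. Corollary \ref{cor:normal}, applied to the closure of $[R,R]$, shows that $R$ is topologically perfect. Hence $C/D$ is central in $R/D$.

Finally, every element of $\widehat G$ has the form $rg$, where $r\in R$ and $\pi(g)$ commutes with $G_{S'}$. The map $x\mapsto[g,x]D$ is a continuous homomorphism from $R$ to the central subgroup $C/D$ of $R/D$, so it is trivial. Therefore both $r$ and $g$ centralize $C/D$, which is the desired contradiction.

We conclude that $C_1=1$. So $C$ is central in $\widehat G$, and has finite order $e$. This proves Theorem \ref{thm:main}.\qed

\begin{rem}
The assumption $\rank_SG\ge2$ enters only through the saving $\ell^{-3}$, as opposed to $\ell^{-2}$, in Lemma \ref{lem:rare}. The argument says nothing about rank one, where Serre's conjecture predicts an infinite kernel. Theorem \ref{thm:zeta} is also used only in that lemma, and any constant below $1$ could replace $31/32$. It is needed because $\ell$ has to avoid the prime divisors of the index $[\cU:\Lambda_\gamma]$, so that $\ell$ must grow with $\gamma$.
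\end{rem}

\end{document}
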